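# Counting hyperbolic Coxeter polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $d\geqslant4$ the number of Coxeter polytopes in $\mathbb H^d$ with at most $N$ facets, or of volume at most $V$, is at most exponential in $N$, respectively in $V$. No restriction is placed on the combinatorial type or on the dihedral angles. Moreover, these polytopes can be listed in time exponential in $N$.

We also construct exponentially many pairwise incommensurable Coxeter polytopes in dimensions $12$, $14$ and $18$. Infinitely many commensurability classes had previously been exhibited in dimensions at most $9$.

## 1. Introduction

By a *Coxeter polytope* we mean a convex polytope of finite volume in $\mathbb H^d$ all of whose dihedral angles have the form $\pi/m$ with integer $m$. Such polytopes exist only in low dimensions. Vinberg [V84] obtained the bound $d\leqslant29$ for compact ones. Recent preprints give $d\leqslant17$ in the compact case and $d\leqslant57$ in general ([Kol26], see also [GZ26]). The known examples reach $d=8$ in the compact case [Bug92] and $d=21$ in general [Bor87].

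The central problems are to classify these polytopes and to construct new ones. So far the classification has advanced one family at a time. Compact polytopes with $d+1$, $d+2$ and $d+3$ facets were listed in [L50, K74, E96, T07], and the case of $d+4$ facets was finished only recently (see [FT08, Bur22, McL26]). Cubes were treated in [JT18] and products of simplices in [Ale22].

This paper concerns all combinatorial types at once. We determine how large the classification is and how hard it is to compute, and we construct new commensurability classes in high dimensions. We do not improve the dimension bounds, and we do not obtain new compact polytopes.

### 1.1. The size of the classification

Allcock [All06] showed that the number of Coxeter polytopes of volume at most $V$ grows at least exponentially in most dimensions up to $19$. For $d\geqslant4$ this number is finite by Wang's theorem [Wan72]. One might expect it to grow faster than exponentially. Indeed, there are at least $N^{cN}$ combinatorial types of simple $d$-polytopes with $N$ facets [She82], and at least $V^{cV}$ hyperbolic $d$-manifolds of volume at most $V$ [BGLM02]. We show that Coxeter polytopes behave differently.

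**Theorem A.** *For every $d\geqslant4$ there is a constant $C$ with the following property. Up to isometry, $\mathbb H^d$ contains at most $C^N$ Coxeter polytopes with at most $N$ facets, and at most $C^V$ Coxeter polytopes of volume at most $V$.*

The statement fails for $d=2,3$, where there are infinitely many triangles and triangular prisms. The proof is constructive and leads to the following.

**Theorem B.** *For every $d\geqslant4$ there are a constant $C$ and an algorithm that, given $N$, lists the Gram matrices of all Coxeter polytopes in $\mathbb H^d$ with at most $N$ facets in time at most $C^N$.*

Thus the compact polytopes with $d+k$ facets can be classified in time exponential in $k$. For $d=4,5,6$ the length of the answer already forces this (see Corollary D).

### 1.2. Commensurability classes

Two Coxeter polytopes are *commensurable* if their reflection groups, after a conjugation, share a subgroup of finite index. Allcock's families are obtained by doubling, so each lies in a single class. Bogachev, Douba and Raimbault [BDR24] found infinitely many classes of compact polytopes for $d=4,5$. Guo, Ma, Zang and Zheng [GMZZ26] found exponentially many classes of non-compact ones for $d=4,5,6,7,9$.

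**Theorem C.** *Let $d\in\{12,14,18\}$. There is $c>1$ such that, for all large $V$, there are at least $c^V$ pairwise incommensurable Coxeter polytopes in $\mathbb H^d$ of volume at most $V$. There are also infinitely many commensurability classes in $\mathbb H^{11}$.*

To our knowledge, $18$ is the largest dimension in which a non-arithmetic Coxeter polytope is known [V14]. Volume and number of facets are comparable (Proposition 3.4), so Theorems A and C, together with [All06, GMZZ26], give the following.

**Corollary D.** *Each of the following counts is $e^{\Theta(x)}$, where $x$ is an upper bound either for the volume or for the number of facets:*

- *the number of compact Coxeter polytopes in $\mathbb H^d$, for $4\leqslant d\leqslant6$;*
- *the number of all Coxeter polytopes in $\mathbb H^d$, for $4\leqslant d\leqslant19$ and $d\ne16,17$;*
- *the number of their commensurability classes, for $d\in\{4,5,6,7,9,12,14,18\}$.*

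Several ideas below are borrowed. Counting graphs by means of separators is a known technique [BBK03, DN10]. The gluing in Section 4 follows Gromov and Piatetski-Shapiro [GPS87] and, for reflection groups, Vinberg [V14]. Distinguishing classes by the pattern of pieces goes back to [Rai13, GL14, BDR24].

## 2. Preliminaries

Throughout, $C,c,C_1,\dots$ denote positive constants that depend only on $d$.

### 2.1. Coxeter polytopes and their nerves

We use the hyperboloid model in $\mathbb R^{d,1}$. A Coxeter polytope with $N$ facets is written as
$$P=\{x\in\mathbb H^d:\langle x,e_i\rangle\leqslant0,\ i=1,\dots,N\},$$
where the $e_i$ are unit vectors. If two facets meet in $\mathbb H^d$, they do so along a ridge with angle $\pi/m_{ij}$, and $\langle e_i,e_j\rangle=-\cos(\pi/m_{ij})$. Otherwise $\langle e_i,e_j\rangle\leqslant-1$. In particular, every non-zero product $\langle e_i,e_j\rangle$ with $i\neq j$ is at most $-\frac12$.

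The *nerve* $G(P)$ is the graph whose vertices are the facets, two facets being joined if they meet in $\mathbb H^d$. We label this edge by $m_{ij}\geqslant2$. The labelled nerve determines the Coxeter presentation of the reflection group $W(P)$. The polytope is a strict fundamental domain for $W(P)$, and the stabilizer of a point of $P$ is generated by the reflections in the facets through it.

A set of facets is *elliptic* if its Gram matrix is positive definite.

**Proposition 2.1** ([V85, Theorem 3.1]). *A set of $k$ facets has a common point in $\mathbb H^d$ if and only if it is elliptic. In that case its intersection is a face of codimension $k$ that lies in no other facet.*

**Proposition 2.2** (Borcherds; see [All06, Theorem 2.2]). *If the Coxeter diagram of an elliptic set has no component of type $A_n$ or $D_5$, then the corresponding face is a Coxeter polytope.*

### 2.2. Lattices

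We use four standard facts about lattices in $\operatorname{Isom}\mathbb H^n$.

- **(L1)** For $n\geqslant3$, isomorphic lattices are conjugate (Mostow, Prasad [Pra73]).
- **(L2)** For $n\geqslant4$, every homomorphism from a lattice to $\mathrm O(n,1)$ sufficiently close to the inclusion is conjugate to the inclusion ([Wei62, GR70]).
- **(L3)** For $n\geqslant2$, covolumes of lattices are bounded below by a positive constant depending on $n$ ([KM68]).
- **(L4)** The number of conjugacy classes of maximal finite subgroups of a lattice in $\mathrm{SO}^0(n,1)$ is at most its covolume times a constant depending on $n$ (Samet [Sam14]).

### 2.3. Separators and sample points

**Theorem 2.3** ([MTTV97]). *Consider $n$ balls in $\mathbb R^q$ such that no point is interior to more than $k$ of them. Then some sphere meets $O_q(k^{1/q}n^{1-1/q})$ of the balls and has at most $\frac{q+1}{q+2}n$ of the others on each side.*

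**Theorem 2.4** ([BPR06, Chapter 13]). *Let $f$ be an integer polynomial of degree at most $4$ in $k$ variables, with coefficients of bit size polynomial in $k$. In time $2^{O(k)}$ one can compute a finite set that meets every connected component of the real zero set of $f$. Its points have algebraic coordinates, given by univariate representations of degree and bit size $2^{O(k)}$.*

## 3. Proof of Theorems A and B

Fix $d\geqslant4$. We first bound the number of nerves, and then the number of ways to label them.

### 3.1. The nerve

A *cap graph* is the intersection graph of a finite family of open round caps in $\mathbb S^{d-1}$ in which no point lies in more than $d$ caps. An induced subgraph of a cap graph is again a cap graph.

**Lemma 3.1.** *The nerve of a Coxeter polytope is a cap graph.*

*Proof.* Represent the points of $\partial\mathbb H^d$ by future isotropic vectors and put $B_i=\{\xi:\langle\xi,e_i\rangle>0\}$. If two facets meet, their hyperplanes cross, so the two caps intersect.

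Conversely, suppose that $\xi\in B_i$ for all $i\in I$. We claim that $I$ is elliptic. The Gram matrix of $I$ has non-positive off-diagonal entries, so its least eigenvalue has an eigenvector $(c_i)$ with $c_i\geqslant0$. If this eigenvalue is not positive, then $z=\sum c_ie_i$ satisfies $\langle z,z\rangle\leqslant0$. Also $\langle x,z\rangle<0$ for every interior point $x$ of $P$, so $z$ lies in the closed future cone. Hence $\langle\xi,z\rangle\leqslant0$, a contradiction.

Thus $|I|\leqslant d$, and by Proposition 2.1 the facets in $I$ meet. $\square$

**Lemma 3.2.** *Put $D=3^{d-1}d$. A cap graph with $n$ vertices has at most $Dn$ edges and at most $2^Dn$ non-empty cliques.*

*Proof.* Let $B(x,r)$ be a smallest cap. Every cap that meets it contains a cap of radius $r$ lying in $B(x,3r)$. The area of $B(x,3r)$ is at most $3^{d-1}$ times that of $B(x,r)$, so $B(x,r)$ meets at most $D$ caps. Delete it and use induction. $\square$

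**Lemma 3.3.** *In time $C^n$ one can produce a list of at most $C^n$ graphs that contains, up to isomorphism, every cap graph with $n$ vertices.*

*Proof.* Choose a point of $\mathbb S^{d-1}$ on the boundary of no cap. Set aside the at most $d$ caps that contain it, project the others stereographically from it, and apply Theorem 2.3. Put $\gamma=1-\frac1{d-1}$.

We obtain constants $a$, $\theta<1$ and $n_0$ such that every cap graph with $n>n_0$ vertices is the union of two induced subgraphs, with $n_1$ and $n_2$ vertices, where
$$n_1,n_2\leqslant\theta n,\qquad 0\leqslant s:=n_1+n_2-n\leqslant an^\gamma. \tag{1}$$

For $n\leqslant n_0$ we list all graphs. For $n>n_0$ we run over all $n_1,n_2$ satisfying (1), take one graph from each of the two shorter lists, choose an ordered $s$-tuple of vertices in each, and identify the tuples. The length $g(n)$ of the resulting list satisfies
$$g(n)\leqslant n^{2+2an^\gamma}\max g(n_1)g(n_2).$$

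Fix $\beta\in(\gamma,1)$ and put $\delta=\theta^\beta+(1-\theta)^\beta-1>0$. By (1) and concavity, $n_1^\beta+n_2^\beta\geqslant(1+\delta)n^\beta$. We may take $n_0$ so large that $(1-\theta)n_0\geqslant2$ and
$$\delta n^\beta\geqslant an^\gamma+(2+2an^\gamma)\log n\qquad\text{for } n>n_0.$$
Choose $\kappa\geqslant1$ such that $\log g(n)\leqslant\kappa(n-n^\beta)$ for $2\leqslant n\leqslant n_0$. For larger $n$, induction gives
$$\log g(n)\leqslant\kappa\big(n+an^\gamma-(1+\delta)n^\beta\big)+(2+2an^\gamma)\log n\leqslant\kappa(n-n^\beta).$$
Each graph is built in polynomial time. $\square$

### 3.2. Volume and the number of facets

**Proposition 3.4.** *A Coxeter polytope $P\subset\mathbb H^d$ with $N$ facets satisfies $cN\leqslant\operatorname{vol}P\leqslant CN$.*

*Proof.* In the Klein model, the barycentric subdivision of the closure of $P$ has one simplex for each complete flag of faces. By Proposition 2.1, a flag is determined by an edge of $P$, one of its two endpoints, and an ordering of the $d-1$ facets containing that edge. Edges of $P$ correspond to cliques of $G(P)$, so there are at most $2(d-1)!\,2^DN$ flags. Hyperbolic $d$-simplices have bounded volume, which proves the upper bound.

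For the lower bound, let $I$ be a maximal elliptic set. Its face $F_I$ is either a finite vertex or an edge with two ideal endpoints. Let $W_I^+$ be the orientation-preserving part of the group generated by the reflections in $I$. Since $|I|\geqslant2$, the fixed set of $W_I^+$ is exactly $F_I$.

Let $W^+$ be the orientation-preserving part of $W(P)$. A finite subgroup of $W^+$ containing $W_I^+$ fixes a point of $F_I$, and therefore equals $W_I^+$. So $W_I^+$ is a maximal finite subgroup of $W^+$. Different sets $I$ give non-conjugate subgroups, because $P$ is a strict fundamental domain.

By (L4) there are at most $C\operatorname{vol}P$ maximal elliptic sets. Each has at most $d$ elements, and every facet belongs to one of them. $\square$

### 3.3. Dihedral angles

For $d\geqslant4$, a small dihedral angle forces a large volume.

**Proposition 3.5.** *For a Coxeter polytope $P\subset\mathbb H^d$ with $N$ facets,*
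$$\sum\sqrt{m_{ij}}\leqslant C_1N,$$
*where the sum runs over the edges of the nerve.*

*Proof.* By Lemma 3.2, the labels less than $7$ contribute at most $\sqrt6\,DN$. Let $R$ be a ridge with label $m\geqslant7$ and normals $e_1,e_2$. Define $r>0$ by
$$\cosh r=\frac1{2\sin(\pi/m)}.$$

Let $e$ be the normal of another facet that is not orthogonal to both $e_1$ and $e_2$. Put $c_i=-\langle e,e_i\rangle\geqslant0$; one of these numbers is at least $\frac12$. The projection $u$ of $e$ to the plane spanned by $e_1,e_2$ satisfies
$$\langle u,u\rangle=\frac{c_1^2+c_2^2+2c_1c_2\cos(\pi/m)}{\sin^2(\pi/m)}\geqslant\cosh^2r.$$
Hence $e-u$ is timelike, and $|\langle p,e\rangle|=|\langle p,e-u\rangle|\geqslant\sinh r$ for every $p\in R$. We have proved:

> $(*)$ The hyperplane of any other facet is either orthogonal to both facets through $R$, or at distance at least $r$ from $R$.

In particular, $R$ is bounded only by hyperplanes of the first kind. It is therefore a Coxeter polytope of dimension $d-2\geqslant2$, and $\operatorname{vol}R\geqslant c$ by (L3).

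Consider the sector $Z(R)$ of all points $p\cosh t+\xi\sinh t$, where $p\in R$, $0\leqslant t<r/2$, and $\xi$ is a unit vector in the span of $e_1,e_2$ with $\langle\xi,e_1\rangle\leqslant0$ and $\langle\xi,e_2\rangle\leqslant0$. By $(*)$ it lies in $P$. Its volume is
$$\frac\pi m\cdot\frac{\cosh^{d-1}(r/2)-1}{d-1}\cdot\operatorname{vol}R.$$
We have $\cosh^2(r/2)>m/4\pi$, and $r$ is bounded away from zero. So this volume is at least $c\,m^{(d-3)/2}\geqslant c\sqrt m$.

Suppose that the sectors of two distinct ridges $R,R'$ with labels $m\geqslant m'\geqslant7$ intersect. Then $R'$ is at distance less than $r$ from $R$. By $(*)$, each facet through $R'$ either contains $R$ or is orthogonal to both facets through $R$. The two facets through $R'$ are not orthogonal to each other and do not both contain $R$, so both are of the second kind. Thus the normal planes of $R$ and $R'$ are orthogonal.

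It follows that each point of $P$ lies in at most $d/2$ sectors. Summing their volumes and applying Proposition 3.4 completes the proof. $\square$

### 3.4. Counting and listing

Call a labelled graph a *candidate of size $n$* if it is a graph from the list of Lemma 3.3, has at most $Dn$ edges, and has integer labels $m\geqslant2$ with $\sum\sqrt m\leqslant C_1n$. By the results above, the labelled nerve of every Coxeter polytope with $n$ facets is isomorphic to a candidate.

*Proof of Theorem A.* A graph with at most $Dn$ edges has at most
$$e^{C_1n}\Big(1+\sum_{m\geqslant2}e^{-\sqrt m}\Big)^{Dn}$$
admissible labellings. So there are at most $C^n$ candidates of size $n$.

Polytopes with isomorphic labelled nerves have isomorphic reflection groups. By (L1) these groups are conjugate, and hence their chambers are isometric. Summing over $n\leqslant N$ gives the first assertion. The second follows from Proposition 3.4. $\square$

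*Proof of Theorem B.* The candidates of size $n\leqslant N$ can be enumerated in exponential time. Fix one of them. Introduce unknown vectors $e_1,\dots,e_n\in\mathbb R^{d,1}$ and a complex unknown $\zeta_{ij}$ for each edge. Impose the equations
$$\langle e_i,e_i\rangle=1,\qquad\langle e_i,e_j\rangle=-\operatorname{Re}\zeta_{ij},\qquad\zeta_{ij}^{m_{ij}}=-1,$$
the last two for edges only.

By repeated squaring, the last equation can be written as a quadratic system with $O(\log m_{ij})$ further unknowns. Since $\sum\log m_{ij}=O(n)$, we obtain quadratic equations in $O(n)$ real unknowns. Let $Z$ be their solution set. Theorem 2.4, applied to the sum of their squares, gives a point in every component of $Z$ in time $C^n$.

Suppose that the candidate is the labelled nerve of a polytope $P$. Let $Z_P\subset Z$ consist of the solutions that have the Gram matrix of $P$ and satisfy $\zeta_{ij}=e^{\pi\sqrt{-1}/m_{ij}}$. This set is non-empty and closed.

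It is also open. A nearby solution has the same $\zeta_{ij}$, so the reflections in its vectors define a homomorphism $W(P)\to\mathrm O(d,1)$ close to a conjugate of the inclusion. By (L2) it is itself conjugate to the inclusion, so the Gram matrix is unchanged. Therefore one of the sample points lies in $Z_P$.

For each sample point we check the following:

1. $\langle e_i,e_j\rangle=-\cos(\pi/m_{ij})$ on edges, and $\langle e_i,e_j\rangle\leqslant-1$ on non-edges.
2. The cone $\{x:\langle x,e_i\rangle\leqslant0\text{ for all }i\}$ has non-empty interior and lies in the closed future or past cone.

These conditions hold exactly when the $e_i$ are the normals of a Coxeter polytope with the given labelled nerve. The second is checked by finding the extreme rays, which requires $O(n^d)$ linear systems.

To remove repetitions, we compare the resulting polytopes pairwise. An isometry is determined by the images of $d+1$ independent normals, so there are at most $n^{d+1}$ maps to try. Every test is a sign determination or a comparison of algebraic numbers of degree and bit size $2^{O(n)}$, and takes time polynomial in these quantities. $\square$

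**Remark 3.6.** By Lemma 3.2, a Coxeter polytope with $N$ facets has at least $\binom N2-DN$ pairs of disjoint facets. Hence for $d\geqslant4$ and $p\geqslant1$ there are at most $C^{\sqrt p}$ Coxeter polytopes in $\mathbb H^d$ with at most $p$ such pairs.

## 4. Proof of Theorem C

### 4.1. Two blocks

Let $K=\mathrm{II}_{17,1}$ be the even unimodular lattice of signature $(17,1)$. Its reflection group has a chamber $\Delta\subset\mathbb H^{17}$ of finite volume. The Coxeter diagram of $\Delta$ is a path on $17$ vertices with one pendant vertex attached to the third vertex and one to the fifteenth; all its edges are simple [V75]. Put
$$L_i=K\oplus\mathbb Zz_i,\qquad\langle z_1,z_1\rangle=2,\quad\langle z_2,z_2\rangle=1.$$
Then $L_2$ is the odd unimodular lattice of signature $(18,1)$. By *roots* of $L_i$ we mean its vectors of norm $1$ or $2$.

**Proposition 4.1** ([V75], see also [AET23], for $L_1$; [VK78] for $L_2$). *The group generated by the reflections in the roots of $L_i$ has a chamber $Q_i\subset\mathbb H^{18}$ of finite volume.*

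1. *The polytope $Q_1$ has $24$ facets. The $21$ simple roots $\alpha$ with $\langle\alpha,L_1\rangle=\mathbb Z$ form a cycle of length $18$ with a pendant vertex at every sixth vertex.*
2. *The polytope $Q_2$ has $37$ facets. The $22$ simple roots of norm $2$ form the complete graph on four vertices with each edge subdivided into four edges.*

*In both cases, every symmetry of this graph is induced by an automorphism of $L_i$ that preserves $Q_i$.*

The mirror of a root $\alpha\neq\pm z_i$ meets $z_i^\perp$ in $\mathbb H^{18}$ only if $\alpha\in K$. Indeed, write $\alpha=k+tz_i$ with $k\in K$ and $t\neq0$.

- For $i=1$ we have $|\langle\alpha,z_1\rangle|\geqslant2$.
- For $i=2$ we have $t\equiv\langle\alpha,\alpha\rangle\pmod2$, because $K$ is even. So $t^2\geqslant\langle\alpha,\alpha\rangle$.

In both cases $\langle\alpha,z_i\rangle^2\geqslant\langle\alpha,\alpha\rangle\langle z_i,z_i\rangle$, and the mirrors are disjoint.

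We may therefore choose $Q_i$ so that $\Delta$ is one of its facets. This facet is orthogonal to all facets that meet it. Those facets form a copy of the diagram of $\Delta$ inside the graph of Proposition 4.1.

Fix a subdiagram $E_6$ of the diagram of $\Delta$. In both graphs, the flip of any $E_6$ extends to a symmetry of the graph. It is a reflection of the cycle in the first graph and a transposition of two branch vertices in the second. Let $\sigma_i$ be the corresponding automorphism of $L_i$.

We have $\sigma_i\Delta\neq\Delta$, since no symmetry of the diagram of $\Delta$ exchanges an arm of length $2$ with the long arm at the same branch vertex. Moreover, $\sigma_iz_i\notin K$: it has norm $1$ if $i=2$, and it has even products with all of $L_1$ if $i=1$. So the facets $\Delta$ and $\sigma_i\Delta$ are disjoint in $\mathbb H^{18}$.

Let $X$ be empty, the subdiagram $D_4\subset E_6$, or $E_6$ itself. Put $d=18-|X|$, so that $d=18$, $14$ or $12$. The face $P_i$ of $Q_i$ corresponding to $X$ is a Coxeter $d$-polytope by Proposition 2.2. We call it the *block of type $i$*.

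Since $\sigma_i$ preserves $X$, the block has two disjoint facets, cut out by $\Delta$ and $\sigma_i\Delta$. We call them its *ends*. Each end is orthogonal to all facets that meet it. Using $\sigma_i$, we identify all four ends of $P_1$ and $P_2$ with the face of $\Delta$ corresponding to $X$.

The block carries the rational structure $Y_i=(L_i\cap X^\perp)\otimes\mathbb Q$ on $\mathbb R^{d,1}$, and the reflections in its facets preserve $Y_i$. Put $U=(K\cap X^\perp)\otimes\mathbb Q$. At either end, with unit normal $\nu$, the identifications above give
$$Y_1=U\oplus\mathbb Q\sqrt2\,\nu,\qquad Y_2=U\oplus\mathbb Q\,\nu. \tag{2}$$

### 4.2. Garlands and their regions

Given a word $w$ in the letters $1,2$, glue the corresponding blocks end to end. Facets that meet a glued end continue straight across it, and all other angles are unchanged. So the result $P_w$ is a Coxeter polytope. Put $\Gamma=W(P_w)$.

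A *run* is a maximal union of consecutive blocks of one type. A *junction* is the common end of two consecutive runs. A *seam* is a $\Gamma$-translate of the hyperplane of a junction.

The facets of $P_w$ that meet a junction are orthogonal to it, and the reflections in them tile its hyperplane by copies of the junction. Hence the stabilizer of a seam acts on it as a lattice. The seams form a locally finite family.

The seams are also pairwise disjoint. Indeed, distinct junctions are disjoint in $P_w$, and the stabilizer of a point of a junction preserves its hyperplane.

The closures of the components of the complement of the seams will be called *regions*. Each region $R$ is tiled by translates of a single run. Its stabilizer $\Gamma_R$ is generated by the reflections in those facets of one such translate that are not junctions.

By (2), all blocks in $R$ carry the same rational structure $Y(R)$, and $\Gamma_R$ preserves it. Put
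$$A(R)=\operatorname{End}_{\mathbb Q}Y(R)\subset\operatorname{End}\mathbb R^{d,1}.$$
This is a $\mathbb Q$-form of $\operatorname{End}\mathbb R^{d,1}$ that contains $\Gamma_R$. We will use the following elementary fact: the rational span of a subset of $A(R)$ is the intersection of $A(R)$ with its real span.

For a hyperplane $H$ with normal $\nu$, let $M(H)$ be the algebra of endomorphisms that preserve both $\mathbb R\nu$ and $\nu^\perp$. If $R_1$ and $R_2$ are the regions on the two sides of a seam $H$, then (2) and the irrationality of $\sqrt2$ give
$$A(R_1)\cap A(R_2)\subset M(H). \tag{3}$$

### 4.3. Seams are commensurability invariants

The next lemma is a form of the density argument of [GPS87].

**Lemma 4.2.** *Let $\Gamma_0$ be a lattice in $\operatorname{Isom}\mathbb H^n$, $n\geqslant3$, that preserves a locally finite family of pairwise disjoint hyperplanes. Let $B$ be the closure of a component of the complement. Then the stabilizer $\Lambda$ of $B$ spans $\operatorname{End}\mathbb R^{n,1}$.*

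*Proof.* The interior of $B$ modulo $\Lambda$ embeds in $\mathbb H^n/\Gamma_0$, so $B/\Lambda$ has finite volume. Hence an ideal point lies in the limit set of $\Lambda$ whenever all its neighbourhoods meet $B$ in infinite volume.

This applies to every ideal point of a hyperplane $H\subset B$. In the Klein model, $B$ contains a cone over $H$. At Euclidean distance $\varepsilon$ from the sphere, this cone has thickness of order $\varepsilon$, while the volume density has order $\varepsilon^{-(n+1)/2}$. The integral $\int_0\varepsilon^{(1-n)/2}d\varepsilon$ diverges for $n\geqslant3$.

The set $B$ either has two boundary hyperplanes or contains a half-space. In both cases it contains two hyperplanes, so the limit set is infinite and spans $\mathbb R^{n,1}$.

Consequently $\Lambda$ preserves no isotropic line and no proper subspace containing a timelike vector. Passing to orthogonal complements, we see that it acts irreducibly. An endomorphism commuting with $\Lambda$ preserves the attracting line of a loxodromic element, so it has a real eigenvalue and is therefore scalar. The claim follows from the density theorem. $\square$

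**Proposition 4.3.** *Let $P_w$ and $P_{w'}$ be placed in $\mathbb H^d$ so that their reflection groups $\Gamma$ and $\Gamma'$ share a subgroup $\Gamma_0$ of finite index. Then $\Gamma$ and $\Gamma'$ have the same seams.*

*Proof.* We first show that a seam $H'$ of $\Gamma'$ cannot meet a seam $H\neq H'$ of $\Gamma$. Suppose that it does. Let $R'$ be a region of $\Gamma'$ adjacent to $H'$, and let $R$ be either of the two regions of $\Gamma$ adjacent to $H$.

The elements of $\Gamma_0$ that preserve $H'$ and each of its sides form a lattice in $\operatorname{Isom}H'$. The seams of $\Gamma$ cut $H'$ along an invariant locally finite family of disjoint hyperplanes, and $R\cap H'$ is the closure of one of the components. Its stabilizer $\Lambda$ in this lattice preserves both $R$ and $R'$. Thus $\Lambda\subset A(R)\cap A(R')$.

By Lemma 4.2, the real span of $\Lambda$ maps onto the full matrix algebra of the linear span of $H'$. This matrix algebra has no one-dimensional representation, so the real span of $\Lambda$ is all of $M(H')$. Therefore
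$$A(R')\cap M(H')=\operatorname{span}_{\mathbb Q}\Lambda\subset A(R).$$
The left-hand side spans $M(H')$ and does not depend on which of the two regions $R$ was chosen. By (3), $M(H')\subset M(H)$. This forces $H'=H$, a contradiction.

So the seams of $\Gamma$ and $\Gamma'$ together form a $\Gamma_0$-invariant family of pairwise disjoint hyperplanes. Each component of its complement lies in a region $R$ of $\Gamma$ and in a region $R'$ of $\Gamma'$. Its stabilizer in $\Gamma_0$ is contained in $A(R)\cap A(R')$ and spans $\operatorname{End}\mathbb R^{d,1}$ by Lemma 4.2. Hence $A(R)=A(R')$.

By (3), the algebra changes exactly when a seam is crossed. So the two families of seams coincide. $\square$

### 4.4. Distinguishing the garlands

Let $v_i=\operatorname{vol}P_i$, and let $a$ be the $(d-1)$-volume of an end. Define the *weight* of a region by
$$t(R)=2a\cdot\frac{\operatorname{vol}(R/\Gamma_R)}{\operatorname{vol}(\partial R/\Gamma_R)}.$$
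It does not change when $\Gamma_R$ is replaced by a subgroup of finite index.

For a run of $\ell$ blocks of type $i$, the weight is $\ell v_i$ if the run has two junctions, and $2\ell v_i$ if it has one. By Proposition 4.3, the adjacency graph of the regions, with these weights, is a commensurability invariant of $P_w$.

*Proof of Theorem C.* Let $d\in\{12,14,18\}$ and fix an integer $\ell$ with $\ell v_1>v_2$. For $\varepsilon\in\{0,1\}^n$ consider the word
$$w(\varepsilon)=1^{\ell+1}\;2\;1^{\ell+\varepsilon_1}\;2\;\cdots\;2\;1^{\ell+\varepsilon_n}\;2\;1^{\ell+2}.$$
The first run has weight $(2\ell+2)v_1$ and the last has weight $(2\ell+4)v_1$. All other runs have weight $v_2$, $\ell v_1$ or $(\ell+1)v_1$. These five numbers are distinct.

A region belonging to a given run is adjacent to regions of each neighbouring run, and to no others. Consider a shortest path from a region of weight $(2\ell+2)v_1$ to a region of weight $(2\ell+4)v_1$. It passes through the runs once each, in order. The weights along this path determine $\varepsilon$.

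Thus the $2^n$ polytopes $P_{w(\varepsilon)}$ are pairwise incommensurable. Their volumes are $O(n)$, which proves the first assertion.

For $d=11$, take for $X$ a subdiagram $D_7$ of the diagram of $\Delta$. It consists of a branch vertex, four vertices of its long arm, and one vertex of each of its other two arms. In the graph of $Q_2$, the transposition exchanging these two arms preserves $X$. It moves $\Delta$, because the two arms have different lengths in the diagram of $\Delta$.

So the block $P_2$ again has two disjoint ends, and $P_1$ has at least one. The garlands with words $1\,2^n\,1$ are therefore defined, and Sections 4.2 and 4.3 apply to them unchanged. Their regions have weights $2v_1$ and $nv_2$, so they fall into infinitely many commensurability classes. $\square$
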